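\documentclass[12pt]{amsart}

\usepackage{amsfonts,amssymb,amsmath,amsthm,enumerate,mathrsfs}

\newcommand{\sm}{\setminus}
\newcommand{\sd}{\bigtriangleup}
\newcommand{\rs}{\mathord{\upharpoonright}}
\newcommand{\SD}{\mathscr{D}}
\newcommand{\SF}{\mathscr{F}}
\newcommand{\SI}{\mathscr{I}}
\newcommand{\SP}{\mathscr{P}}
\newcommand{\card}[1]{\left| #1 \right|}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\Fin}{\mathtt{Fin}}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{question}{Question}

\title{Isomorphisms between the algebras $\SP(\lambda)/\SI_\kappa$}
\author{Claude}
\date{Autonomous unpublished manuscript}

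\begin{document}

\begin{abstract}
We prove in ZFC that the spaces of uniform ultrafilters on two distinct infinite cardinals are never homeomorphic. Equivalently, the Boolean algebras $\SP(\kappa)/\SI_\kappa$, where $\SI_\kappa$ consists of the sets of size less than $\kappa$, are pairwise nonisomorphic. This answers Question 47 of van Douwen, Monk and Rubin. More generally, the isomorphism type of $\SP(\lambda)/\SI_\kappa$ determines both $\kappa$ and $\lambda$. It follows that the corresponding quotients of infinite symmetric groups are pairwise nonisomorphic, and we show that this can fail for quotients of their normal subgroups. We also show that every automorphism of $\SP(\kappa^+)/\SI_\kappa$ fixes a club of ordinals.
\end{abstract}

\maketitle

\section{Introduction}

For infinite cardinals $\kappa\le\lambda$, let $\SP(\lambda)/\SI_\kappa$ be the algebra of subsets of $\lambda$ modulo those of cardinality less than $\kappa$. A basic question about these algebras is whether two different pairs of cardinals can give isomorphic ones. The algebra has cardinality $2^\lambda$, so the question is easy under the Generalized Continuum Hypothesis. In ZFC it splits into two problems.

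The first concerns the algebras $\SP(\kappa)/\SI_\kappa$, whose Stone spaces are the spaces $U(\kappa)$ of uniform ultrafilters. Question 47 in the 1980 list of van Douwen, Monk and Rubin \cite{DMR} asks whether two of them can be isomorphic. The two cardinals would need to have the same cofinality, and power sets of the same size. Van Douwen \cite{vD} showed that there is at most one $n<\omega$ for which $U(\omega_n)$ is homeomorphic to some other $U(\lambda)$. Whether $\omega^*=U(\omega)$ can be homeomorphic to $U(\lambda)$ for an uncountable $\lambda$ is among the problems collected by Hart and van Mill \cite{HvM1,HvM2}.

In the second problem $\kappa$ is fixed and $\lambda$ varies. For $\kappa=\omega$, Balcar and Frankiewicz \cite{BF} reduced it to the pair $\SP(\omega)/\Fin$, $\SP(\omega_1)/\Fin$, which is the Katowice Problem (see \cite{CDHV}). Larson and McKenney \cite[Theorem 2.5]{LM} observed that for any regular $\kappa$ the same argument leaves only the pair $\SP(\kappa)/\SI_\kappa$, $\SP(\kappa^+)/\SI_\kappa$. Because of this exceptional pair, several of their theorems apply only to automorphisms which preserve cardinality.

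Our main result (Theorem \ref{thm:uniform}) settles the first problem: in ZFC, $U(\kappa)$ and $U(\lambda)$ are homeomorphic only if $\kappa=\lambda$. A related argument handles the second problem for all $\kappa$, regular or singular, including $\kappa=\omega$. Together they give a complete classification (Theorem \ref{thm:classification}): the algebra $\SP(\lambda)/\SI_\kappa$ determines the pair $(\kappa,\lambda)$. One cannot prove this by showing that all isomorphisms are induced by functions, since these algebras can have nontrivial automorphisms, at uncountable cardinals as well as at $\omega$ \cite{KS,PZ}.

The starting point is familiar from work on the Katowice Problem. An isomorphism turns a partition of the larger cardinal into a family of $\kappa^+$ subsets of $\kappa$ on which arbitrary $2$-colorings can be glued together. We use this family on the \emph{index set} of a second partition. The isomorphism need not commute with unions of pieces of that partition, and we measure the error on each piece. Gluing limits how large these errors can be, while the difference between the two cardinals produces errors beyond that limit.

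Section \ref{sec:prelims} contains the lemmas on gluing. Theorem \ref{thm:uniform} is proved in Section \ref{sec:uniform}, and the classification is completed in Section \ref{sec:card}. In Section \ref{sec:groups} we apply it to the isomorphism problem for quotients of symmetric groups, and show that one instance of that problem is independent of ZFC, relative to large cardinals. In Section \ref{sec:fixed} we show that every automorphism of $\SP(\kappa^+)/\SI_\kappa$ has a club of ordinal fixed points, which answers Questions 1(f) and 2(c) of \cite{LM}. Some questions are listed in Section \ref{sec:questions}.

\subsection{Notation}

We follow the notation of \cite{LM}. The ideal of subsets of cardinality less than $\kappa$ of a given set is $\SI_\kappa$, the class of $A$ in the relevant quotient is $[A]$, and $A\sim_\kappa B$ means that $\card{A\sd B}<\kappa$. If $\pi$ is an isomorphism between quotients, then $\pi^*$ denotes a fixed \emph{selector} for $\pi$, that is, a map with $\pi([A])=[\pi^*(A)]$ for all $A$. We write $\pi_*$ for a fixed selector for $\pi^{-1}$. The letters $\kappa,\lambda,\mu,\nu$ denote infinite cardinals.

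\section{Preliminaries}
\label{sec:prelims}

The first lemma is well known.

\begin{lemma}
\label{lemma:cf}
The least cardinality of a subset of $\SP(\kappa)/\SI_\kappa$ with no supremum is $\cf\kappa$.
\end{lemma}

\begin{proof}
The union of fewer than $\cf\kappa$ sets represents their supremum. Now let $A_i$ ($i<\cf\kappa$) be disjoint sets of size $\kappa$, and let $[B]$ be an upper bound for their classes. Choose sets $E_i\subseteq A_i\cap B$ of size less than $\kappa$ whose union $E$ has size $\kappa$. Then $[B\sm E]$ is a strictly smaller upper bound.
\end{proof}

\begin{definition}
A sequence $\langle a_\xi:\xi<\theta\rangle$ of subsets of $\kappa$ is \emph{uniformizable} if for every choice of sets $b_\xi\subseteq a_\xi$ there is a $u\subseteq\kappa$ such that $u\cap a_\xi\sim_\kappa b_\xi$ for all $\xi<\theta$.
\end{definition}

For $\kappa=\omega$ these are the strong $Q$-sequences of \cite{Steprans}, and in that case the next lemma is standard (see \cite{CDHV}).

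\begin{lemma}
\label{lemma:unif}
Let $\pi:\SP(\kappa)/\SI_\kappa\to\SP(X)/\SI_\nu$ be an isomorphism, and let $A_\xi$ $(\xi<\theta)$ be pairwise disjoint subsets of $X$. Then $\langle\pi_*(A_\xi):\xi<\theta\rangle$ is uniformizable.
\end{lemma}

\begin{proof}
Given $b_\xi\subseteq\pi_*(A_\xi)$, let $U=\bigcup_\xi(\pi^*(b_\xi)\cap A_\xi)$. Then $[U\cap A_\xi]=\pi([b_\xi])$ for each $\xi$, so $u=\pi_*(U)$ works.
\end{proof}

We will need a version of uniformization with no error at all.

\begin{lemma}
\label{lemma:exact}
Suppose that $\kappa<\lambda$, $\nu\le\lambda$ and $\SP(\kappa)/\SI_\kappa\cong\SP(\lambda)/\SI_\nu$. Then there are sets $a_{\xi,\zeta}\in[\kappa]^\kappa$ $(\xi<\kappa^+$, $\zeta<\kappa)$ such that for every choice of sets $b_{\xi,\zeta}\subseteq a_{\xi,\zeta}$ there is a $u\subseteq\kappa$ satisfying
\[
\forall\xi<\kappa^+\;\exists\zeta<\kappa\quad u\cap a_{\xi,\zeta}=b_{\xi,\zeta}.
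\]
\end{lemma}

\begin{proof}
Partition $\lambda$ into $\kappa^+$ sets of size $\lambda$. Lemma \ref{lemma:unif} gives a uniformizable sequence $\langle a_\xi:\xi<\kappa^+\rangle$ of sets of size $\kappa$. Partition each $a_\xi$ into sets $a_{\xi,\zeta}$ ($\zeta<\kappa$) of size $\kappa$. Given the sets $b_{\xi,\zeta}$, choose $u$ with $u\cap a_\xi\sim_\kappa\bigcup_\zeta b_{\xi,\zeta}$ for all $\xi$. For each $\xi$ the error has size less than $\kappa$, so it misses some $a_{\xi,\zeta}$.
\end{proof}

The usual way of making $\kappa$ almost disjoint sets disjoint requires $\kappa$ to be regular. For uniformizable sequences this restriction can be removed.

\begin{lemma}
\label{lemma:disjoint}
If $\langle a_\xi:\xi<\kappa\rangle$ is a uniformizable sequence of subsets of $\kappa$, then there are pairwise disjoint sets $a'_\xi$ with $a'_\xi\sim_\kappa a_\xi$ for all $\xi<\kappa$.
\end{lemma}

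\begin{proof}
Taking $b_\xi=a_\xi$ and $b_\eta=\emptyset$ shows that $\card{a_\xi\cap a_\eta}<\kappa$ for $\xi\ne\eta$. If $\kappa$ is regular, let $a'_\xi=a_\xi\sm\bigcup_{\eta<\xi}a_\eta$.

Suppose that $\kappa$ is singular. Choose distinct points $x_{\xi,\eta,\gamma}\in a_\xi\cap a_\eta$, for all triples $\xi<\eta<\gamma<\card{a_\xi\cap a_\eta}$ with $a_\xi\cap a_\eta$ infinite. This can be done in order of increasing $\gamma$: when we reach a triple, at most $\card{\gamma+1}^3<\card{a_\xi\cap a_\eta}$ points have been used. For $\xi<\eta$, let $w_{\xi,\eta}$ be the set of all points $x_{\xi,\eta,\gamma}$. Then $\card{w_{\xi,\eta}}=\card{a_\xi\cap a_\eta}$ whenever $\card{a_\xi\cap a_\eta}>\card{\eta}+\aleph_0$.

Let $b_\xi=\bigcup_{\eta>\xi}w_{\xi,\eta}$, and choose $u$ so that each $e_\xi=(u\cap a_\xi)\sd b_\xi$ has size less than $\kappa$. Since $w_{\xi,\eta}$ is contained in both $b_\xi$ and $a_\eta\sm b_\eta$, it is contained in $e_\xi\cup e_\eta$. So, with $\theta_\xi=\card{e_\xi}+\card{\xi}+\aleph_0<\kappa$, we have
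\[
\card{a_\xi\cap a_\eta}\le\max\{\theta_\xi,\theta_\eta\}\qquad(\xi\ne\eta).
\]
The sets $a'_\xi=a_\xi\sm\bigcup\{a_\eta:\eta\ne\xi,\ \theta_\eta\le\theta_\xi\}$ are pairwise disjoint. If $\theta_\eta\le\theta_\xi$ then $\eta<\theta_\xi^+$, so $\card{a_\xi\sm a'_\xi}\le\theta_\xi^+<\kappa$.
\end{proof}

\section{Spaces of uniform ultrafilters}
\label{sec:uniform}

This section is devoted to the main theorem. Its proof uses only Lemmas \ref{lemma:cf} and \ref{lemma:exact}.

\begin{theorem}
\label{thm:uniform}
If $\kappa<\lambda$ are infinite cardinals, then $\SP(\kappa)/\SI_\kappa$ and $\SP(\lambda)/\SI_\lambda$ are not isomorphic. Equivalently, $U(\kappa)$ and $U(\lambda)$ are not homeomorphic.
\end{theorem}

\begin{proof}
Suppose otherwise, and fix an isomorphism
\[
\pi:\SP(\kappa\times\kappa)/\SI_\kappa\to\SP(\lambda)/\SI_\lambda.
\]
By Lemma \ref{lemma:cf}, $\kappa$ and $\lambda$ have the same cofinality $\mu$. In particular $\lambda$ is singular. Fix an increasing sequence of cardinals $\lambda_i$ ($i<\mu$), cofinal in $\lambda$, with $\lambda_0>\kappa$. Call a subset of $\lambda$ \emph{small} if it has size less than $\lambda$.

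For $b\subseteq\kappa$ let $H(b)=\pi^*(b\times\kappa)$, and for $k<\kappa$ let $V_k=H(\{k\})$. Each $V_k$ has size $\lambda$. The error of $H(b)$ on $V_k$ is the small set
\[
D(b,k)=
\begin{cases}
V_k\sm H(b)&\text{if }k\in b,\\
V_k\cap H(b)&\text{if }k\notin b.
\end{cases}
\]
Given a family $\SD$ of small sets and a cardinal $\nu<\lambda$, say that a set is \emph{$(\SD,\nu)$-covered} if it is contained in the union of finitely many members of $\SD$ and a set of size at most $\nu$.

\begin{claim}
\label{claim:errors}
Let $a\in[\kappa]^\kappa$, and let $\SD$ be a family of at most $\kappa$ small sets. Then there is a $b\subseteq a$ such that for every $\nu<\lambda$ there is a $k\in a$ for which $D(b,k)$ is not $(\SD,\nu)$-covered.
\end{claim}

\begin{proof}
For $j<\mu$, let $N_j$ be the union of the members of $\SD$ of size at most $\lambda_j$. Each $N_j$ is small, and every finite union of members of $\SD$ is contained in some $N_j$.

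Partition $a$ into sets $a^i$ ($i<\mu$) of size $\kappa$. For $i,j<\mu$ and $k\in a^i$, choose a set
\[
E_{k,j}\subseteq (V_k\cap H(a))\sm\Bigl(N_j\cup\bigcup_{l<i}H(a^l)\Bigr)
\]
of size $\lambda_i$. This is possible because the right-hand side is obtained from $V_k$ by removing fewer than $\cf\lambda$ small sets. Let $Y$ be the union of all the sets $E_{k,j}$. Then $Y\subseteq H(a)$, and for each $l<\mu$,
\[
Y\cap H(a^l)\subseteq\bigcup\{E_{k,j}:i\le l,\ k\in a^i,\ j<\mu\}.
\]
Since $\kappa<\lambda_l$, this set has size at most $\lambda_l$, so it is small.

Choose $y\subseteq a\times\kappa$ with $\pi([y])=[Y]$. Then $\card{y\cap(a^l\times\kappa)}<\kappa$ for all $l<\mu$. Let $b$ be the projection of $y$ to the first coordinate. Then $\card{b\cap a^l}<\kappa$ for all $l<\mu$. Since $y\subseteq b\times\kappa$, the set $Z=Y\sm H(b)$ is small.

Given $\nu<\lambda$, choose $i<\mu$ with $\lambda_i>\nu+\card{Z}$, and choose $k\in a^i\sm b$. For every $j<\mu$,
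\[
E_{k,j}\sm Z\subseteq (V_k\cap H(b))\sm N_j=D(b,k)\sm N_j.
\]
The set on the left has size $\lambda_i>\nu$. So $D(b,k)$ is not $(\SD,\nu)$-covered.
\end{proof}

Fix sets $a_{\xi,\zeta}$ as in Lemma \ref{lemma:exact}. We choose sets $b_{\xi,\zeta}\subseteq a_{\xi,\zeta}$ by recursion on $\xi<\kappa^+$. At stage $\xi$, let
\[
\SD_\xi=\{D(a_{\eta,\zeta},k):\eta\le\xi,\ \zeta,k<\kappa\}\cup\{D(b_{\eta,\zeta},k):\eta<\xi,\ \zeta,k<\kappa\}.
\]
This family has size at most $\kappa$. For each $\zeta<\kappa$, let $b_{\xi,\zeta}$ be given by Claim \ref{claim:errors}, applied to $a_{\xi,\zeta}$ and $\SD_\xi$.

Let $u$ be as in Lemma \ref{lemma:exact}. For each $\xi$, choose $\zeta$ with $u\cap a_{\xi,\zeta}=b_{\xi,\zeta}$, and write $c_\xi=a_{\xi,\zeta}$ and $d_\xi=b_{\xi,\zeta}$. Since $\pi$ is a homomorphism, the set
\[
Z_\xi=H(d_\xi)\sd(H(u)\cap H(c_\xi))
\]
is small. As $\cf\lambda\le\kappa$, there are a $\nu<\lambda$ and a set $S\subseteq\kappa^+$ of size $\kappa^+$ such that $\card{Z_\xi}\le\nu$ for all $\xi\in S$. For each $\xi\in S$, choose $k_\xi\in c_\xi$ so that $D(d_\xi,k_\xi)$ is not $(\SD_\xi,\nu)$-covered.

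There are $\eta<\xi$ in $S$ with $k_\eta=k_\xi$. Call this common value $k$. Since $k\in c_\eta\cap c_\xi$,
\[
k\in d_\xi\iff k\in u\iff k\in d_\eta.
\]
If $\alpha\in V_k$ lies outside $D(c_\xi,k)\cup D(c_\eta,k)\cup Z_\xi\cup Z_\eta$, then $\alpha\in H(c_\xi)\cap H(c_\eta)$, and so
\[
\alpha\in H(d_\xi)\iff\alpha\in H(u)\iff\alpha\in H(d_\eta).
\]
It follows that
\[
D(d_\xi,k)\subseteq D(d_\eta,k)\cup D(c_\xi,k)\cup D(c_\eta,k)\cup Z_\xi\cup Z_\eta.
\]
The first three sets on the right belong to $\SD_\xi$, and the last two have size at most $\nu$. This contradicts the choice of $k_\xi$.
\end{proof}

\section{Preservation of cardinality}
\label{sec:card}

We now keep the ideal fixed and vary the underlying set. Here Lemma \ref{lemma:exact} is used to show that an isomorphism would be induced by a function on each of $\kappa^+$ disjoint sets.

\begin{theorem}
\label{thm:successor}
For every infinite cardinal $\kappa$, the algebras $\SP(\kappa)/\SI_\kappa$ and $\SP(\kappa^+)/\SI_\kappa$ are not isomorphic.
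\end{theorem}

\begin{proof}
Suppose that $\pi:\SP(\kappa)/\SI_\kappa\to\SP(\kappa\times\kappa^+)/\SI_\kappa$ is an isomorphism. By Lemmas \ref{lemma:unif} and \ref{lemma:disjoint}, there are pairwise disjoint sets $v_k\subseteq\kappa$ ($k<\kappa$) with $\pi([v_k])=[\{k\}\times\kappa^+]$. For $b\subseteq\kappa$, let
\[
v(b)=\bigcup_{k\in b}v_k,\qquad H(b)=\pi^*(v(b)),\qquad D(b)=H(b)\sd(b\times\kappa^+).
\]
The set $D(b)$ meets each $\{k\}\times\kappa^+$ in fewer than $\kappa$ points, so $\card{D(b)}\le\kappa$.

\begin{claim}
\label{claim:rows}
There are $a\in[\kappa]^\kappa$ and $\delta<\kappa^+$ such that for all $b\subseteq a$ and all $\alpha\in[\delta,\kappa^+)$, we have $\card{D(b)\cap(a\times\{\alpha\})}<\kappa$.
\end{claim}

\begin{proof}
Suppose not, and fix sets $a_{\xi,\zeta}$ as in Lemma \ref{lemma:exact}. For each $\xi$ and $\zeta$ we can choose $b_{\xi,\zeta}\subseteq a_{\xi,\zeta}$ and $\alpha_{\xi,\zeta}\ge\xi$ such that $R_{\xi,\zeta}=a_{\xi,\zeta}\times\{\alpha_{\xi,\zeta}\}$ is disjoint from $D(a_{\xi,\zeta})$ and meets $D(b_{\xi,\zeta})$ in $\kappa$ points. Let $u$ be given by Lemma \ref{lemma:exact}.

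Fix $\xi$, choose $\zeta$ with $u\cap a_{\xi,\zeta}=b_{\xi,\zeta}$, and drop the subscripts. We have $H(b)\sim_\kappa H(u)\cap H(a)$ and $R\subseteq H(a)$. Hence $D(u)\cap R\sim_\kappa D(b)\cap R$, and so $D(u)$ contains a point whose second coordinate is at least $\xi$. Since $\xi<\kappa^+$ was arbitrary, this contradicts $\card{D(u)}\le\kappa$.
\end{proof}

Fix $a$ and $\delta$ as in Claim \ref{claim:rows}.

\begin{claim}
\label{claim:trivial}
For each $\alpha\in[\delta,\kappa^+)$ there is a function $e_\alpha:a\to\kappa$ such that for all $c\subseteq\kappa$,
\[
\pi^*(c)\cap(a\times\{\alpha\})\sim_\kappa e_\alpha^{-1}(c)\times\{\alpha\}.
\]
\end{claim}

\begin{proof}
Let $r=\pi_*(a\times\{\alpha\})$. By Claim \ref{claim:rows},
\begin{equation}
\label{eq:row}
\pi([v(b)\cap r])=[b\times\{\alpha\}]\qquad\text{for all }b\subseteq a.
\end{equation}
In particular $a_0=\{k\in a:v_k\cap r=\emptyset\}$ has size less than $\kappa$. Choose $e_\alpha(k)\in v_k\cap r$ for $k\in a\sm a_0$, and let $s$ be the set of these points. Define $e_\alpha$ arbitrarily on $a_0$.

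There is a $b\subseteq a\sm a_0$ with $\pi([r\sm s])=[b\times\{\alpha\}]$. By \eqref{eq:row}, $r\sm s\sim_\kappa v(b)\cap r$. The latter set contains $\card{b}$ points of $s$, so $\card{b}<\kappa$. Thus $r\sim_\kappa s$.

Given $c\subseteq\kappa$, let $b'=e_\alpha^{-1}(c)\sm a_0$. Then $c\cap s=v(b')\cap s$, so $c\cap r\sim_\kappa v(b')\cap r$. The claim now follows from \eqref{eq:row}.
\end{proof}

Let $W=a\times[\delta,\kappa^+)$, and for $n<\kappa$ let $W_n=\{(k,\alpha)\in W:e_\alpha(k)=n\}$. By Lemmas \ref{lemma:unif} and \ref{lemma:disjoint} again, there are pairwise disjoint sets $w_n\subseteq\kappa$ with $\pi([w_n])=[W_n]$. We may assume that every member of $w_n$ is greater than $n$. Define $c\subseteq\kappa$ by recursion, putting $m\in c$ if and only if $m\in w_n$ for some $n\notin c$. Then $w_n\subseteq c$ if $n\notin c$, and $w_n\cap c=\emptyset$ if $n\in c$. So the set
\[
T=\{(k,\alpha)\in W:(k,\alpha)\in\pi^*(c)\iff e_\alpha(k)\in c\}
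\]
meets each $W_n$ in fewer than $\kappa$ points, and $\card{T}\le\kappa$. But by Claim \ref{claim:trivial}, $T$ meets $a\times\{\alpha\}$ for every $\alpha\in[\delta,\kappa^+)$. This is a contradiction.
\end{proof}

Theorems \ref{thm:uniform} and \ref{thm:successor} give the classification.

\begin{theorem}
\label{thm:classification}
Let $\kappa\le\lambda$ and $\kappa'\le\lambda'$ be infinite cardinals. Then $\SP(\lambda)/\SI_\kappa$ and $\SP(\lambda')/\SI_{\kappa'}$ are isomorphic if and only if $\kappa=\kappa'$ and $\lambda=\lambda'$.
\end{theorem}

\begin{proof}
Let $\pi$ be an isomorphism. If $\pi([A])=[B]$, then $\pi$ restricts to an isomorphism from $\SP(A)/\SI_\kappa$ to $\SP(B)/\SI_{\kappa'}$. Take $B\subseteq\pi^*(\kappa)$ of size $\kappa'$. Then $\pi_*(B)$ has size $\kappa$, so $\kappa=\kappa'$ by Theorem \ref{thm:uniform}.

Now fix $\kappa$, and suppose toward a contradiction that $\nu\ge\kappa$ is least such that $\SP(\nu)/\SI_\kappa\cong\SP(\nu')/\SI_\kappa$ for some $\nu'>\nu$. By minimality, a subset of $\nu'$ of size $\nu^+$ corresponds to a set of size $\nu$, so we may assume that $\nu'=\nu^+$. Suppose that $[A]$ corresponds to $[B]$, and that one of $A$ and $B$ has size less than $\nu$. Then either both have size less than $\kappa$ or, by minimality, they have the same size. So the isomorphism induces one between $\SP(\nu)/\SI_\nu$ and $\SP(\nu^+)/\SI_\nu$, contrary to Theorem \ref{thm:successor}.
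\end{proof}

For $\kappa<\nu\le\lambda^+$, the quotient $[\lambda]^{<\nu}/\SI_\kappa$ is a Boolean ring, and it has a unit exactly when $\nu=\lambda^+$.

\begin{corollary}
\label{cor:rings}
Suppose that $\kappa<\nu\le\lambda^+$, that $\kappa'<\nu'\le(\lambda')^+$, and that $\pi:[\lambda]^{<\nu}/\SI_\kappa\to[\lambda']^{<\nu'}/\SI_{\kappa'}$ is an isomorphism. Then $\kappa=\kappa'$, $\nu=\nu'$, and $\card{A}=\card{B}$ whenever $\pi([A])=[B]\ne0$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:classification} below each nonzero element. This gives the first and last assertions. Hence the intervals $[\kappa,\nu)$ and $[\kappa,\nu')$ contain the same cardinals.
\end{proof}

In particular every automorphism of $\SP(\lambda)/\SI_\kappa$ is cardinality-preserving, so that hypothesis can be dropped from the results of \cite{LM}.

\section{Quotients of symmetric groups}
\label{sec:groups}

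Let $\Sym_\kappa(\lambda)$ be the group of permutations of $\lambda$ which move fewer than $\kappa$ points. For $\kappa<\nu\le\lambda^+$, let
\[
G(\kappa,\nu,\lambda)=\Sym_\nu(\lambda)/\Sym_\kappa(\lambda).
\]
The isomorphism problem for these groups goes back to Scott \cite{Scott} (see the introduction of \cite{ST}). We use the following theorem of Rubin; see \cite[Sections 1 and 3]{ST} for the statement and a proof.

\begin{theorem}[Rubin]
\label{thm:rubin}
The ring $[\lambda]^{<\nu}/\SI_\kappa$ is interpretable in $G(\kappa,\nu,\lambda)$, uniformly in $\kappa$, $\nu$ and $\lambda$. In particular, if two of these groups are isomorphic, then so are the corresponding rings.
\end{theorem}

Combining this with Corollary \ref{cor:rings} and Theorem \ref{thm:classification} gives the following.

\begin{corollary}
\label{cor:groups}
If $G(\kappa,\nu,\lambda)\cong G(\kappa',\nu',\lambda')$, then $\kappa=\kappa'$ and $\nu=\nu'$. The groups $\Sym(\lambda)/\Sym_\kappa(\lambda)$, for infinite cardinals $\kappa\le\lambda$, are pairwise nonisomorphic.
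\end{corollary}

The next theorem shows that in the first statement one cannot also conclude that $\lambda=\lambda'$. The hypothesis of its first part holds in $L$, and that of the second is consistent relative to large cardinals \cite{LMS}.

\begin{theorem}
\label{thm:independent}
Let $G=G(\aleph_0,\aleph_1,\aleph_\omega)$ and $G'=G(\aleph_0,\aleph_1,\aleph_{\omega+1})$.
\begin{enumerate}
\item If GCH and $\square_{\aleph_\omega}$ hold, then $G\cong G'$.
\item If $(\aleph_{\omega+1},\aleph_\omega)\twoheadrightarrow(\aleph_1,\aleph_0)$, then $G\not\cong G'$.
\end{enumerate}
\end{theorem}

The first part uses the sage Davies trees of D.~Soukup and L.~Soukup \cite{SS}, which Brian and Dow \cite{BD} have used to build automorphisms of $\SP(\omega)/\Fin$. The result we need from \cite{SS} is the following. Assume GCH and $\square_{\aleph_\omega}$, let $\theta$ be a sufficiently large regular cardinal, and let $p\in H(\theta)$. Then there are countably closed $M_\alpha\prec H(\theta)$ ($\alpha<\aleph_{\omega+1}$), each of size $\aleph_1$, such that
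\begin{itemize}
\item $p$ and $\langle M_\beta:\beta<\alpha\rangle$ belong to $M_\alpha$,
\item every countable subset of $\aleph_{\omega+1}$ belongs to some $M_\alpha$,
\item each $\bigcup_{\beta<\alpha}M_\beta$ is a countable union of countably closed elementary submodels of $H(\theta)$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:independent}]
(1) A \emph{matching} is a set $\SF$ of countable partial injections from $\aleph_\omega$ to $\aleph_{\omega+1}$, containing the empty function, such that any two members agree at all but finitely many points of their common domain, and likewise for their inverses. Its \emph{domain ideal} is generated by the finite sets and the domains of its members. Its \emph{range ideal} is defined similarly. Call $\SF$ \emph{tame} if $\card{\SF}\le\aleph_\omega$ and the restriction of either ideal to any countable set is countably generated.

\begin{claim}
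\label{claim:extend}
If $\SF$ is a tame matching and $x\subseteq\aleph_\omega$ is countable, then there is an $f$ with domain $x$ such that $\SF\cup\{f\}$ is a matching. One can instead prescribe any countable subset of $\aleph_{\omega+1}$ as the range of $f$.
\end{claim}

\begin{proof}
Choose $f_n\in\SF$ and pairwise disjoint sets $x_n\subseteq x\cap\dom f_n$ ($n<\omega$) which generate the domain ideal on $x$, modulo finite sets. The sets $y_n=f_n''(x_n)$ are pairwise almost disjoint. For each $g\in\SF$, the set $\ran g\cap y_n$ is infinite for only finitely many $n$, since the same is true of $\dom g\cap x_n$. Choose $g_m\in\SF$ ($m<\omega$) whose ranges generate the range ideal on $\bigcup_ny_n$, modulo finite sets.

Form $y'_n$ by removing from $y_n$ the sets $y_m$ for $m<n$, and those sets $y_n\cap\ran g_m$ with $m\le n$ which are finite. Then $y'_n$ is cofinite in $y_n$, and $f'=\bigcup_nf_n\rs f_n^{-1}(y'_n)$ is injective. Each $\ran g_m$ meets only finitely many $y'_n$. So for every $g\in\SF$, the set $\ran g\cap\ran f'$ is almost covered by finitely many $y'_n$, and $\dom g\cap\dom f'$ is almost covered by finitely many $x_n$. Hence $\SF\cup\{f'\}$ is a matching.

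The set $x\sm\dom f'$ has finite intersection with the domain of each member of $\SF$. Write $\SF$ as an increasing union of sets $\SF^n$ of size at most $\aleph_n$. Choose distinct points $z_n$, with $z_n$ outside $\ran f'$ and outside the ranges of the members of $\SF^n$. Extend $f'$ to $f$ by mapping $x\sm\dom f'$ injectively into $\{z_n:n<\omega\}$. The same argument works with the two sides exchanged.
\end{proof}

Take models $M_\alpha$ as above, with $p$ a wellordering of $H(\aleph_{\omega+2})$. We build a continuous increasing chain of matchings $\SF_\alpha$ ($\alpha<\aleph_{\omega+1}$), starting with $\{\emptyset\}$ and adding at most $\aleph_1$ functions at each step. The ideals of $\SF_\alpha$ will be generated by the finite sets and those countable subsets of $\aleph_\omega$, respectively $\aleph_{\omega+1}$, which lie in $\bigcup_{\beta<\alpha}M_\beta$. Write this union as $\bigcup_jN_j$, with countably many countably closed $N_j\prec H(\theta)$. The restriction of either ideal to a countable set $x$ is generated modulo finite sets by the sets $x\cap N_j$, so $\SF_\alpha$ is tame. We make all choices using $p$, so that $\SF_\alpha\in M_\alpha$.

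To obtain $\SF_{\alpha+1}$, apply Claim \ref{claim:extend} $\omega_1$ times. In this way make each countable subset of $\aleph_\omega$ in $M_\alpha$ a domain, and each countable subset of $\aleph_{\omega+1}$ in $M_\alpha$ a range. At each step the current matching consists of $\SF_\alpha$ and countably many members of $M_\alpha$. It is therefore tame and belongs to $M_\alpha$, so the next function can be chosen in $M_\alpha$.

Let $\SF$ be the union of the chain. Given a permutation $\sigma$ of $\aleph_\omega$ with countable support, choose $f\in\SF$ whose domain contains the support. Extend $f\sigma f^{-1}$ by the identity to a permutation of $\aleph_{\omega+1}$. Modulo finitely supported permutations, the result depends only on the class of $\sigma$ in $G$. This defines a homomorphism from $G$ to $G'$, and the inverses of the members of $\SF$ define its inverse.

(2) Suppose that $G\cong G'$. By Theorem \ref{thm:rubin} there is an isomorphism $\pi$ from $[\aleph_{\omega+1}]^{<\aleph_1}/\Fin$ to $[\aleph_\omega]^{<\aleph_1}/\Fin$. Let $A_\xi$ ($\xi<\aleph_{\omega+1}$) be disjoint countably infinite subsets of $\aleph_{\omega+1}$. Apply the hypothesis to a structure with functions sending $\xi$ to the members of $\pi^*(A_\xi)$. We obtain a countable $x\subseteq\aleph_\omega$ which contains $\pi^*(A_\xi)$ for uncountably many $\xi$. Then the countable set $\pi_*(x)$ meets uncountably many $A_\xi$, which is impossible.
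\end{proof}

\section{Fixed points}
\label{sec:fixed}

A set $A$ is a \emph{fixed point} of an automorphism $\pi$ if $\pi([A])=[A]$, and it is \emph{nontrivial} if $[A]$ is neither $0$ nor $1$. Larson and McKenney \cite[Section 7]{LM} showed that a cardinality-preserving automorphism of $\SP(\omega_1)/\Fin$ with only nonstationarily many ordinal fixed points would give $2^{\aleph_0}=2^{\aleph_1}$. They asked whether there can be an automorphism with no nontrivial fixed points. We show that neither kind exists.

Fix an automorphism $\pi$ of $\SP(\kappa^+)/\SI_\kappa$. By Corollary \ref{cor:rings}, it induces an automorphism of $\SP(\kappa^+)/\SI_{\kappa^+}$. In this section \emph{almost all} means all but boundedly many $\alpha<\kappa^+$, and we identify functions which agree almost everywhere. The next lemma extends a device from the proof of \cite[Theorem 3.4]{LM}.

\begin{lemma}
\label{lemma:los}
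There is a permutation $f\mapsto\pi f$ of the functions from $\kappa^+$ to $H(\kappa^+)$ such that, for every first-order formula $\varphi$, evaluated in $H(\kappa^+)$ with parameters,
\[
\pi^*(\{\alpha:\varphi(f_1(\alpha),\dots,f_n(\alpha))\})\sim_{\kappa^+}\{\alpha:\varphi(\pi f_1(\alpha),\dots,\pi f_n(\alpha))\}.
\]
\end{lemma}

\begin{proof}
For $f:\kappa^+\to\SP(\kappa)$, let
\[
\pi f(\alpha)=\{i<\kappa:\alpha\in\pi^*(\{\beta:i\in f(\beta)\})\}.
\]
This map fixes constant functions, and the same definition with $\pi_*$ gives its inverse. For such functions, we prove the equivalence for second-order formulas over $\kappa$ with a pairing function, by induction on the formula. Atomic formulas and connectives are immediate. For a quantifier over $\kappa$, note that a union of $\kappa$ sets represents their supremum in $\SP(\kappa^+)/\SI_{\kappa^+}$. For an existential quantifier over $\SP(\kappa)$, choose a function giving witnesses. Applying $\pi$ to such a function gives one inclusion, and applying $\pi^{-1}$ gives the other.

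Finally, members of $H(\kappa^+)$ are coded by subsets of $\kappa$, by means of wellfounded extensional relations. The set of codes is second-order definable, as are equality and membership between the coded sets. So the map and the equivalence pass to $H(\kappa^+)$.
\end{proof}

Call $f$ \emph{invariant} if $\pi f=f$. By Lemma \ref{lemma:los}, the map $f\mapsto\pi f$ commutes with definable operations, applied pointwise. It also commutes with the formation of $\omega$-sequences, as one sees by applying the lemma to each coordinate.

\begin{theorem}
\label{thm:fixed}
For every automorphism $\pi$ of $\SP(\kappa^+)/\SI_\kappa$, there is a club of $\delta<\kappa^+$ such that $\pi([\delta])=[\delta]$.
\end{theorem}

\begin{proof}
Let $C_0$ be the club consisting of $0$ and the limit ordinals $\delta$ such that $\pi^*(\gamma)\cup\pi_*(\gamma)\subseteq\delta$ for all $\gamma<\delta$. For $\delta\in C_0$, let $L_\delta=\delta\sm\pi^*(\delta)$ and $K_\delta=\pi_*(\delta)\sm\delta$, as in \cite[Section 7]{LM}. Then $\pi([K_\delta])=[L_\delta]$. Let $S=\{\delta\in C_0:\card{L_\delta}=\kappa\}$. It suffices to show that $S$ is nonstationary, since the same argument then applies to $\pi^{-1}$.

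Say that $L\subseteq\delta$ is a \emph{ladder} on $\delta$ if $\card{L}=\kappa$ and $\card{L\cap\gamma}<\kappa$ for all $\gamma<\delta$. A set is a ladder on at most one ordinal. If $\delta\in S$, then $L_\delta$ is a ladder on $\delta$, because $[\gamma]\le\pi([\delta])$ for all $\gamma<\delta$.

We define decreasing clubs $C_j$, each containing $0$, and functions $\Lambda_j:\kappa^+\to H(\kappa^+)$, for $j<\omega$. Write $h_j(\alpha)=\max(C_j\cap(\alpha+1))$. Let $\Lambda_0(\alpha)=\{L_{h_0(\alpha)}\}$. Given $C_j$ and $\Lambda_j$, let
\begin{align*}
\Lambda_{j+1}(\alpha)&=\pi\Lambda_j(\alpha)\cup\pi^{-1}\Lambda_j(\alpha)\cup\bigcup\{\Lambda_j(\beta):h_j(\beta)=h_j(\alpha)\},\\
F_j(\alpha)&=\langle(h_j(\gamma),\Lambda_j(\gamma)):\gamma<h_j(\alpha)\rangle.
\end{align*}
For each $\gamma$ and almost all $\alpha$, $F_j(\alpha)$ is a sequence whose $\gamma$th entry is $(h_j(\gamma),\Lambda_j(\gamma))$. By Lemma \ref{lemma:los} the same holds for $\pi F_j$ and $\pi^{-1}F_j$. So we can choose $C_{j+1}\subseteq C_j$ such that, whenever $h_{j+1}(\alpha)>0$, both $\pi F_j(\alpha)$ and $\pi^{-1}F_j(\alpha)$ are sequences extending $F_j(\alpha)\rs h_{j+1}(\alpha)$.

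Let $C=\bigcap_jC_j$, $h(\alpha)=\max(C\cap(\alpha+1))$ and $\Lambda(\alpha)=\bigcup_j\Lambda_j(\alpha)$. For each $\alpha$, the ordinals $h_j(\alpha)$ are nonincreasing and eventually equal to $h(\alpha)$. It follows that $\Lambda$ is constant on each fiber of $h$.

By construction $\pi\Lambda\subseteq\Lambda$ and $\pi^{-1}\Lambda\subseteq\Lambda$ almost everywhere, so $\Lambda$ is invariant. Since $h(\alpha)$ is the least of the lengths of the $F_j(\alpha)$, the choice of the clubs gives $\pi h\ge h$ and $\pi^{-1}h\ge h$. So $h$ is invariant. Each function $\alpha\mapsto F_j(\alpha)\rs h(\alpha)$ is then invariant too, and hence so is
\[
\Phi(\alpha)=(h(\alpha),\ \Lambda(\alpha),\ h\rs h(\alpha),\ \Lambda\rs h(\alpha)).
\]

Define $A\subseteq\kappa^+$ by recursion, putting $\alpha\in A$ if and only if some $L\in\Lambda(\alpha)$ is a ladder on $h(\alpha)$ with $\card{L\cap A}<\kappa$. Then $A$ is a union of fibers of $h$. The set $A\cap h(\alpha)$ and the truth value of $\alpha\in A$ are uniformly definable from $\Phi(\alpha)$. So $\alpha\mapsto A\cap h(\alpha)$ is invariant, and $\pi^*(A)\sd A$ is contained in some $\gamma_0<\kappa^+$.

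Suppose that $\delta\in S\cap C$ and $\delta>\gamma_0$. The set $K_\delta$ is contained in $h^{-1}(\{\delta\})$. If $\delta\notin A$, then $K_\delta\cap A=\emptyset$, so $\card{L_\delta\cap A}<\kappa$. Then $L_\delta$ witnesses that $\delta\in A$, a contradiction. Hence $\delta\in A$, so $K_\delta\subseteq A$ and $\card{L_\delta\sm A}<\kappa$.

Call a function $\Gamma$ \emph{good} if, for almost all $\alpha$, every $L\in\Gamma(\alpha)$ which is a ladder on $h(\alpha)$ satisfies $\card{L\sm A}<\kappa$. We have just shown that $\Lambda_0$ is good. If $\Gamma$ is good then so are $\pi\Gamma$ and $\pi^{-1}\Gamma$, by Lemma \ref{lemma:los} and the invariance of $h$ and $\alpha\mapsto A\cap h(\alpha)$. Each fiber of $h_j$ is contained in a fiber of $h$, so by induction every $\Lambda_j$ is good. Thus $\Lambda$ is good, and $A$ is bounded. Since $A$ contains every member of $S\cap C$ above $\gamma_0$, the set $S$ is nonstationary.
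\end{proof}

\begin{corollary}
If $\kappa<\lambda$, then every automorphism of $\SP(\lambda)/\SI_\kappa$ has a nontrivial fixed point.
\end{corollary}

\begin{proof}
By \cite[Corollary 6.3]{LM}, this holds if $\kappa$ is regular and $\lambda>\kappa^+$, and it holds for cardinality-preserving automorphisms if $\kappa$ is uncountable. In view of Corollary \ref{cor:rings}, only $\SP(\omega_1)/\Fin$ remains, and there Theorem \ref{thm:fixed} applies.
\end{proof}

\section{Open questions}
\label{sec:questions}

Theorem \ref{thm:independent} deals with a single pair of groups, and leaves the following open.

\begin{question}
Is it consistent that the groups $G(\kappa,\nu,\lambda)$ are pairwise nonisomorphic? Is this consistent for the rings $[\lambda]^{<\nu}/\SI_\kappa$?
\end{question}

The proof of Theorem \ref{thm:uniform} uses the Boolean operations, so it does not apply to linear isomorphisms.

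\begin{question}
Can $C(U(\kappa))$ and $C(U(\lambda))$ be isomorphic as Banach spaces for distinct infinite cardinals $\kappa$ and $\lambda$?
\end{question}

\end{document}
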